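\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
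\DeclareMathOperator{\re}{Re}

\title{Gaussian fluctuations of the permanent of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\log|\per W|$ is asymptotically normal when $W$ is a large real symmetric Wigner matrix whose entries have vanishing third moment. The variance is $\frac13\log N$, one third of that of the log-determinant. For symmetric Bernoulli matrices the permanent therefore has size $N^{-1/12+o(1)}\sqrt{N!}$; this size was previously known up to a factor $N^{o(N)}$ \cite{KS}. The ingredients are (1) a duality between moments of the permanent and integrals over a corner of fixed size, (2) a regularization which makes the fourth moment tractable, (3) the central limit theorem for the characteristic polynomial at the spectral edges \cite{BMP}, (4) a comparison argument for the logarithm of a norm built from all the minors.
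\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the distribution of the permanent $\per W=\sum_{\pi\in S_N}\prod_iW_{i\pi(i)}$ of a random symmetric matrix. We first recall what is known for matrices with independent entries, and compare with the determinant in both settings.

\subsection{Non-Hermitian matrices}
Let $A$ have independent centered entries of variance one. The determinant of $A$ is a product of distances from rows to subspaces, and this leads to a central limit theorem for $\log|\det A|$ \cite{NV}. The permanent has no such interpretation. By a combinatorial argument, Tao and Vu \cite{TV1} showed that $|\per A|=N^{N/2+o(N)}$ with high probability for Bernoulli entries. Exponential estimates were obtained in \cite{HKS,Chen}. For Gaussian entries, Koehler and Leung \cite{KL1} proved the conjecture of Aaronson and Arkhipov \cite{AA} that $|\per A|$ is typically within a polynomial factor of $\sqrt{N!}$.

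\subsection{Hermitian matrices}
For Wigner matrices, the central limit theorem for the log-determinant was proved by Tao and Vu \cite{TV2} under a four moment condition, and by Bourgade and Mody \cite{BM} in general. In the real case, with entries of variance $1/N$, it reads
\begin{equation}\label{det}
\frac{\log|\det W|+\frac N2}{\sqrt{\log N}}\to\mathrm N(0,1).
\end{equation}
These proofs work with the eigenvalues, which do not determine the permanent.

The arguments for non-Hermitian permanents use the independence of the rows, and \cite{TV1} points out that the symmetric case is left untouched. Vu \cite[Conjecture 6.11]{Vu} conjectured that a symmetric Bernoulli matrix $M$ typically satisfies $|\per M|=N^{N/2+o(N)}$. Kwan and Sauermann \cite{KS} proved this, and we know of no sharper lower bound.

More is known about the polynomial $\per(z-W)$, whose study was begun by Fyodorov \cite{Fyo}. Its zeros accumulate on the segment $\ii[-2,2]$ \cite{FY}, and away from this segment it is approximated by a power of a determinant \cite{KL2}. The permanent itself is the value at the center of the segment, where these results do not apply.

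\subsection{Statement of results}

\begin{definition}\label{def}
A Wigner matrix is a real symmetric $N\times N$ matrix $W=(x_{ij}/\sqrt N)$ with $(x_{ij})_{i\le j}$ independent. The off-diagonal variables have a common law with
\[
\E x_{ij}=0,\qquad \E x_{ij}^2=1,\qquad \E x_{ij}^3=0,
\]
and the diagonal variables have a common centered law. The two laws do not depend on $N$ and have moments of all orders. When they are $\mathrm N(0,1)$ and $\mathrm N(0,2)$, $W$ is a GOE matrix.
\end{definition}

Our main result is the counterpart of \eqref{det} for the permanent.

\begin{theorem}\label{main}
For every Wigner matrix, in distribution as $N\to\infty$,
\[
\frac{\log|\per W|+\frac N2-\frac16\log N}{\sqrt{\frac13\log N}}\to\mathrm N(0,1).
\]
\end{theorem}

For a uniformly random symmetric $\pm1$ matrix $M$, Stirling's formula turns this into
\[
\frac{\log|\per M|-\frac12\log N!+\frac1{12}\log N}{\sqrt{\frac13\log N}}\to\mathrm N(0,1).
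\]
For $\det M$, the constants $\frac1{12}$ and $\frac13$ become $\frac14$ and $1$. Thus the permanent typically exceeds the determinant in absolute value by a factor $N^{1/6+o(1)}$. The next theorem explains these constants.

\begin{theorem}\label{edge}
For the GOE,
\[
\log|\per W|=-\tfrac12\log|\det(4-W^2)|+O_\P\big((\log N)^{1/5}\big).
\]
\end{theorem}

\begin{remark}
The assumption on the third moment is used only in Lemma \ref{comparison}. We expect it to be unnecessary but have not removed it. We do not treat complex Hermitian matrices.
\end{remark}

\subsection{Outline of the proof}
Expanding along the last row and column writes the permanent as a quadratic form. Its size is governed by the mean square $U$ of the minors of codimension one, so we study $U$.

\smallskip\noindent\emph{First step: duality.}
For the GOE, we condition on the spectrum. The $k$th moment of the permanent becomes the integral of an $N$th power against the law of a $2k\times2k$ corner of $W$ (Section \ref{sec:dual}). Dualities of this kind appear in \cite{Fyo}. For $k=2$ the integral is comparable to $|\det(4-W^2)|^{-1}$. This resembles the analysis of the spherical spin glass at critical temperature \cite{Lan,JKOP}.

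\smallskip\noindent\emph{Second step: regularization.}
We want to show that $U$ is close to its conditional mean. The idea of comparing a critical partition function with its average over rotations is taken from Du and Huang \cite{DH}, who carry it out in $L^2$ for the Sherrington--Kirkpatrick model. Here a direct $L^2$ computation is obstructed by corners of low rank, which dominate the integral for $k=4$. In Section \ref{sec:reg} we replace the permanent by a polynomial which is close to it for typical spectra and which suppresses these corners.

\smallskip\noindent\emph{Third step: fourth moments.}
In Section \ref{sec:four} we localize the fourth moments of the new polynomial near an explicit set of orthogonal matrices. The Poincar\'e inequality on $SO(N)$ then gives the concentration of $U$.

\smallskip\noindent\emph{Fourth step: comparison.}
The function $\log U$ is too singular for a replacement argument. In Section \ref{sec:conc} we use instead a weighted norm of all the minors, whose logarithmic derivatives are controlled by construction.

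\subsection{Notation}
We write $\|\cdot\|$ for the Hilbert--Schmidt norm and $\|\cdot\|_\op$ for the operator norm. Positive constants $c,C$ do not depend on $N$ or on the minors under consideration. We abbreviate ``with probability tending to one'' to w.h.p. With $\rho_{sc}$ the semicircle law on $[-2,2]$, put
\[
\ell(\zeta)=\int\log|\zeta-x|\,\rd\rho_{sc}(x),\qquad L(\zeta)=\log|\det(\zeta-W)|-N\ell(\zeta).
\]
Then $\ell(2+u)=\frac12+u+O(u^{3/2})$ for $u\ge0$. For the GOE, the central limit theorem of \cite{BMP}, applied at the two edges, states that
\begin{equation}\label{bmp}
\Big(\tfrac23\log N\Big)^{-1/2}\Big(L(2)+\tfrac16\log N,\ L(-2)+\tfrac16\log N\Big)\to\mathrm N(0,\Id).
\end{equation}
Finally, we fix
\[
\omega=(\log N)^{1/10},\qquad z=2+\omega N^{-2/3},\qquad d_*=(\log N)^2N^{-1/3}.
\]

\section{Reduction to a Finite Dimensional Integral}\label{sec:dual}

Let $\mu=(I,J)$ be a pair of subsets of $\{1,\dots,N\}$ of the same size $|\mu|$. Let $p_\mu$ be $e^{N/2}$ times the permanent of $W$ with the rows in $I$ and the columns in $J$ deleted; the empty permanent is $1$. Write $\mu+ij=(I\cup\{i\},J\cup\{j\})$ and $p_{ij}=p_{\emptyset+ij}$. Any object indexed by $\mu+ij$ is zero if $i\in I$ or $j\in J$. Define
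\[
U(\mu,\mu')=\frac1{N^2}\sum_{i,j}p_{\mu+ij}\,p_{\mu'+ij},\qquad U=U(\emptyset,\emptyset),\qquad T_\mu=\frac1N\sum_ip_{\mu+ii}.
\]
Most of the paper is devoted to the following estimate.

\begin{proposition}\label{gauss}
For the GOE there are a function $h$ of the spectrum with
\begin{equation}\label{h}
\log h=-L(2)-L(-2)+O_\P\big((\log N)^{1/5}\big),
\end{equation}
and an event $\cG$ which holds w.h.p.\ and on which $h=N^{1/3+o(1)}$, such that for all $l\ge1$ and $|\mu|,|\mu'|\le l$,
\[
\E\big[\one_\cG\,p_\mu^4\big]\le C^lN^{2/3+o(1)},\qquad
\E\big[\one_\cG\,T_\mu^4\big]+\E\Big[\one_\cG\big(U(\mu,\mu')-\tfrac h2\one_{\mu=\mu'}\big)^2\Big]\le C^lN^{1/2}.
\]
\end{proposition}

Until Section \ref{sec:comp}, $W$ is a GOE matrix. We denote by $\E_O$ the expectation given the spectrum, that is, the average over $OWO^T$ with $O$ uniform in $SO(N)$.

\subsection{Duality}
For a polynomial $v$ and a symmetric matrix $\Sigma$, not necessarily real or positive, the \emph{Gaussian expectation} of $v$ with covariance $\Sigma$ means $v(\partial)e^{x^T\Sigma x/2}|_{x=0}$. It is given by Wick's formula.

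Let $Z\in\R^{N\times2}$ have rows $Z_i$. For a polynomial $v(Z)$, let $f_v(W)$ be $e^{N/2}$ times its Gaussian expectation when the two columns are independent with covariance $W$. With $\xi_i=(Z_{i1}+\ii Z_{i2})/\sqrt2$, Wick's formula gives
\[
p_\mu=f_{v_\mu},\qquad v_\mu=\prod_{i\notin I}\xi_i\prod_{j\notin J}\bar\xi_j .
\]
The rows outside $I\cup J$ are called \emph{regular}. Each carries the factor $|\xi_i|^2=\frac12Z_iZ_i^T$.

For $k$ replicas $Z=(Z^1,\dots,Z^k)\in\R^{N\times2k}$, let $\langle\cdot\rangle_R$ be the Gaussian expectation under which the \emph{rows} are independent with covariance $R$. We view $R$ as a $k\times k$ array of $2\times2$ blocks $R_{ab}$. Inside an expectation, $R$ is the upper left $2k\times2k$ corner of $W$. Its density is proportional to $e^{-N\|R\|^2/4}$, with a polynomial normalization.

\begin{lemma}\label{dual}
We have $\E_O[f_{v_1}\cdots f_{v_k}]=e^{kN/2}\,\E_O\langle v_1\otimes\dots\otimes v_k\rangle_R$.
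\end{lemma}

\begin{proof}
Write $Z=X(Z^TZ)^{1/2}$ with $X$ an orthonormal frame. Since $O^TX$ is a uniform frame,
$\E_Oe^{\frac12\Tr Z^TWZ}=\E_Oe^{\frac12\Tr RZ^TZ}$. Apply $(v_1\otimes\dots\otimes v_k)(\partial)$ at $Z=0$.
\end{proof}

For symmetric $2\times2$ matrices $Q=(Q_1,\dots,Q_k)$, the contribution of one row is
\begin{equation}\label{psi}
\psi_Q(R)=\Big\langle\prod_{a=1}^k\tfrac12Z_1^aQ_a(Z_1^a)^T\Big\rangle_R
=\sum_{\pi\in S_k}\ \prod_{(a_1\dots a_j)\in\pi}\tfrac12\Tr\big(Q_{a_1}R_{a_1a_2}Q_{a_2}\cdots R_{a_ja_1}\big),
\end{equation}
where the product is over the cycles of $\pi$. We write $\psi$ when all $Q_a=\Id$. For instance, $\E_O(\per W)^k=\E_O\psi(R)^N$.

\subsection{The critical sets}
For $k=2,4$, let $\cC_k$ be the set of real symmetric $R$ obtained by splitting $\{1,\dots,k\}$ into pairs, taking $R_{ab}$ orthogonal when $\{a,b\}$ is a pair, and taking all other blocks zero. Let $\cC_+=\{\Id\}$, for which $k=2$. When $\cC$ is one of these three sets, we write $d=\dist(R,\cC)$. We denote by $x_i$ the absolute values of the eigenvalues of $R$.

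The function $\psi$ is invariant under permutations of the blocks and under conjugation by $O(2)^k$. So near $\cC_4$ we may assume that $R=R_0+E$, where the nonzero blocks of $R_0$ are identities in positions $12,21,34,43$, and $E_{12},E_{34}$ are symmetric. Let $E^\parallel$ be the orthogonal projection of $E$ on the $14$-dimensional space
\begin{equation}\label{flat}
E_{11}=E_{22}=m\Id,\quad E_{33}=E_{44}=m'\Id,\quad \Tr E_{12}=\Tr E_{34}=0,\quad E_{23}=E_{14},\quad E_{13}=E_{24},
\end{equation}
and let $E^\perp=E-E^\parallel$. Near $\cC_2$ we keep the first two indices only, and $E^\parallel$ has dimension $3$. Near $\cC_+$ we take $R_0=\Id$, and $E^\parallel$ consists of the off-diagonal blocks, of dimension $4$.

\begin{lemma}\label{local}
In each case there is a positive definite quadratic form $q$ such that, for small $d$,
\[
\log\psi(R)=\tfrac14\|R\|^2-\tfrac k2+\tfrac16\sum_i(x_i-1)^3-q(E^\perp)+O\big(\|E^\perp\|d^2+d^4\big).
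\]
Moreover, $\sum_i(x_i-1)=O(\|E^\perp\|+d^2)$ and $\max_i(1-x_i)\ge cd-C\|E^\perp\|$.
\end{lemma}

\begin{proof}
Up to $O(d^2)$, the numbers $x_i-1$ are the eigenvalues of $S=\frac12(R_0E+ER_0)$. If $E^\perp=0$, then $S=R_0E$ has trace zero and norm $\|E\|$. This gives the last two claims.

Consider $\cC_4$, and put $m_a=\frac12\Tr R_{aa}$. Let $t_a$ be the trace of the product of the blocks around the triangle which avoids $a$. Up to $O(d^4)$,
\begin{align*}
\psi={}&\big(\tfrac12\|R_{12}\|^2+m_1m_2\big)\big(\tfrac12\|R_{34}\|^2+m_3m_4\big)+\sum_am_at_a\\
&+\Tr R_{12}R_{23}R_{34}R_{41}+\Tr R_{12}R_{24}R_{43}R_{31}.
\end{align*}
Hence $\log\psi-\frac14\|R\|^2+2$ has no constant or linear term, and its quadratic term is $-q$, with
\begin{align*}
2q={}&(\Tr E_{12})^2+(\Tr E_{34})^2+(m_1-m_2)^2+(m_3-m_4)^2+\tfrac12\sum_a\|E_{aa}-m_a\Id\|^2\\
&+\|E_{23}-E_{14}\|^2+\|E_{13}-E_{24}\|^2.
\end{align*}
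On the space \eqref{flat}, with $X=E_{23}$ and $Y=E_{13}$, the cubic term is
\[
\Tr E_{12}(XX^T+YY^T)+\Tr E_{34}(X^TX+Y^TY)+2(m+m')\Tr XY^T.
\]
This equals $\frac16\Tr S^3$, because $S$ is conjugate to the direct sum of the two symmetric matrices with diagonal blocks $E_{12}\pm m$, $E_{34}\pm m'$ and off-diagonal block $X\pm Y$. A cubic form vanishing on \eqref{flat} is $O(\|E^\perp\|d^2)$, so the expansion follows.

The case of $\cC_2$ follows by restriction. For $\cC_+$ we have $\psi=m_1m_2+\frac12\|R_{12}\|^2$. Then $q=\sum_a\big((m_a-1)^2+\frac14\|R_{aa}-m_a\Id\|^2\big)$, and both cubic terms vanish when $E^\perp=0$.
\end{proof}

We now collect the estimates on the law of the corner which we need. Set
\[
\mathcal I(\cC)=e^{kN/2}\,\E_O\big[\psi(R)^N\one_{d\le d_*}\big],\qquad h=\mathcal I(\cC_2).
\]

\begin{lemma}\label{corner}
For each $t\in(0,1)$ there is a function $\Phi\ge0$ of the spectrum with the following properties. Put $\varphi(R)=\E[\Phi\,|\,R]$ if $k=4$, and $\varphi(R)=\P(\|W\|_\op<z\,|\,R)$ if $k=2$.
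\begin{enumerate}
\item[(i)] W.h.p., $\|W\|_\op<z$ and $\Phi\ge N^{-2/3-o(1)}$.
\item[(ii)] For $k=4$, $\varphi$ is entire and $|\varphi(R)|\le C_N(1+\|R\|)^{32}e^{3tN\|\im R\|}$.
\item[(iii)] For real $R$, with $c$ independent of $t$,
\[
\varphi(R)\le(1+\|R\|)^{-100}\exp\big(-ctN\min(1,\|R\|_\op-1)_+^3+o(N)\big).
\]
\item[(iv)] For each of the sets $\cC$ and each $C'$, there is $d_1>0$ such that
\[
e^{kN/2}\,\E\big[\varphi(R)\psi(R)^Ne^{C'Nd^4}\one_{d_*\le d\le d_1}\big]\le e^{-(\log N)^2}.
\]
\item[(v)] We have $\E[\Phi\,\mathcal I(\cC_4)]\le N^{o(1)}$, and $\mathcal I(\cC_+)\le N^{-2/3+o(1)}$ w.h.p. The function $h$ satisfies \eqref{h}.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}. By \eqref{bmp} and \eqref{h}, $h=N^{1/3+o(1)}$ w.h.p.

\section{Regularization of the Permanent}\label{sec:reg}

In this section $\sigma,\eta\in(0,\frac12)$ are arbitrary constants. They will be chosen in Section \ref{sec:four}.

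\subsection{Definition}
Let $\kappa=2\lfloor N/4\rfloor$. Give the polynomials of degree at most $\eta N$ the inner product of the measure $(\frac{1+x}2)^\kappa\frac{\rd x}2$ on $[-1,1]$. Let $K_0$ be the polynomial which represents evaluation at $1$, and let $K(x)=(\frac{1+x}2)^\kappa K_0(x)$. Then
\begin{equation}\label{K}
|K(x)|\le N^C\Big(\frac{1+x}2\Big)^{\kappa/2}\ \text{ on }[-1,1],\qquad |K_0|\le e^{\e(\eta)N}\ \text{ on any fixed compact subset of }\mathbb C,
\end{equation}
where $\e(\eta)\to0$ as $\eta\to0$. Indeed, the supremum on $[-1,1]$ of a polynomial of degree at most $N$ is at most $N+1$ times its $L^2(\rd x/2)$ norm. Apply this to $(\frac{1+x}2)^{\kappa/2}K_0$, whose squared norm is $K_0(1)$, to get the first bound. In particular $|K_0|\le N^Ce^{\sqrt\eta N}$ on $[1-\sqrt\eta,1]$. The Bernstein--Walsh inequality extends this to a compact set at the cost of a factor $(C/\sqrt\eta)^{\eta N}$.

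For $n=(n_0,n_1,n_2)\in\mathbb C^3$, put
\[
Q_n=\begin{pmatrix}n_0+\ii n_1&\ii n_2\\ \ii n_2&n_0-\ii n_1\end{pmatrix}.
\]
Then $\det Q_n=n_0^2+n_1^2+n_2^2$, and $Q_n$ is unitary for $n\in S^2$. We call $(1,0,0)$ the pole. For a symmetric $2\times2$ matrix $Y$, let $v_\mu(n,Y)$ be $v_\mu$ with the factor of each regular row replaced by $\frac12Z_iQ_nZ_i^T+\frac\ii2\Tr Q_nY$. Under $\langle\cdot\rangle_R$, the effect of $Y$ is to add $\ii Y$ to the corresponding diagonal block of $R$.

Let $c_0=0$ and $c_\pm=\pm\Id$. For $\bullet\in\{0,+,-\}$, define
\begin{equation}\label{T}
\cT_\bullet v_\mu=\Big(\frac N{4\pi}\Big)^3\int_{\|c-c_\bullet\|\le\eta}\rd c\int\rd Y\int_{S^2}\rd n\ K(n_0)\,e^{-\frac{N\|Y\|^2}{4(1-\sigma)}-\frac{\ii N}2\Tr cY}\,v_\mu(n,Y).
\end{equation}
Here $c$ and $Y$ are real symmetric, and $\rd n$ is the uniform probability measure. Put $f_\mu=f_{\cT_0v_\mu}$ and $f^\pm_\mu=f_{\cT_\pm v_\mu}$. These functions are real, because complex conjugation acts on $\cT_\bullet v_\mu$ as a change of sign of the second column of $Z$. Define $\tilde U(\mu,\mu')$ and $\tilde T_\mu$ by replacing $p$ with $f$ in $U(\mu,\mu')$ and $T_\mu$.

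\begin{proposition}\label{second}
W.h.p.\ the spectrum is such that, for all $l\ge1$ and $|\mu|,|\mu'|\le l$:
\begin{enumerate}
\item[(i)] $p_\mu=f_\mu+p'_\mu+p''_\mu$, with $\E_O(p'_\mu)^4\le C^lN^{-4/3+o(1)}$ and $\E_O(p''_\mu)^2\le C^le^{-cN}$;
\item[(ii)] $\big|\E_O\tilde U(\mu,\mu')-\frac h2\one_{\mu=\mu'}\big|\le C^lN^{o(1)}$.
\end{enumerate}
\end{proposition}

\subsection{A family of seminorms}
Let $M$ and $A\ge0$ be real symmetric $2\times2$ matrices in a bounded set. Put $\tilde v=\exp(\frac12\sum_i\partial_{Z_i}M\partial_{Z_i}^T)v$. Let $\|v\|_{M,A}$ be the norm of $Z\mapsto\tilde v(ZA^{1/2})$ in the Fock space, where the monomials $Z^\alpha/\sqrt{\alpha!}$ are orthonormal. This seminorm is multiplicative over rows and invariant under $SO(N)$. Wick's formula and the polar decomposition of $R_{12}$ give
\begin{equation}\label{CS}
|\langle v\otimes v'\rangle_R|\le\|v\|_{R_{11},A_1}\|v'\|_{R_{22},A_2},\qquad A_1=(R_{12}R_{21})^{1/2},\quad A_2=(R_{21}R_{12})^{1/2}.
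\end{equation}
A regular row of $v_\mu(n,Y)$ has squared seminorm
\begin{equation}\label{row}
\big|\tfrac12\Tr Q_n(M+\ii Y)\big|^2+\tfrac12\|A^{1/2}Q_nA^{1/2}\|^2,
\end{equation}
which is at most $\frac12(\|M\|^2+\|Y\|^2+\|A\|^2)$ for $n\in S^2$. Since $x\le e^{x-1}$,
\begin{equation}\label{B}
\|v_\mu(n,Y)\|_{M,A}\le C^lB\,e^{N\|Y\|^2/4},\qquad B=B(M,A)=e^{N(\|M\|^2+\|A\|^2-2)/4}.
\end{equation}
Say that a family of polynomials indexed by $\mu$ is \emph{small at} $(M,A)$ if its seminorm is at most $C^le^{-cN}B$ on a neighborhood of $(M,A)$.

\begin{lemma}\label{small}
\begin{enumerate}
\item[(a)] The seminorms of $v_\mu$ and $\cT_\bullet v_\mu$ are at most $C^lN^CB$. These families are small unless $M=m\Id$ with $m^2+\frac12\|A\|^2=1$.
\item[(b)] $\cT_\bullet v_\mu$ is small if $\|M-c_\bullet\|>\eta$.
\item[(c)] $\cT_0v_\mu-v_\mu$ is small at $(0,\Id)$, and $\cT_\pm v_\mu-v_\mu$ is small at $(\pm\Id,0)$.
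\end{enumerate}
\end{lemma}

\begin{proof}
The bound in (a) follows from \eqref{K} and \eqref{B}. These also show that the part of \eqref{T} where $n$ is away from the pole, or $Y$ is away from $0$, is small. At the pole and $Y=0$, the inequalities leading to \eqref{B} are strict except in the stated case. This proves (a).

In the integral over $Y$, shift $\ii Y$ to $\ii Y+x$ with $x$ real. The bound from \eqref{B} is multiplied by $\exp(\frac N2\Tr(M-c)x+O(N\|x\|^2))$. With $x$ a small multiple of $c-M$, this integral has seminorm at most $C^lB\,e^{-c'N\|M-c\|^2}$. This proves (b). By Fourier inversion, it also shows that when $M=c_\bullet$ the family $\cT_\bullet v_\mu-\int K(n_0)v_\mu(n,0)\,\rd n$ is small.

Let $F(\cos\theta)$ be the average over $\phi$ of $v_\mu(n,0)$, with $n=(\cos\theta,\sin\theta\cos\phi,\sin\theta\sin\phi)$. Then $F$ is a polynomial and $F(1)=v_\mu$. At the points in (c), and for $\im\theta=\tau$, the quantity \eqref{row} is at most $\cosh2\tau\le e^{2\tau^2}$. So near these points $\|F\|\le C^le^{2N\tau^2}B$ on the ellipse $\im\theta=\tau$. Truncating the Chebyshev series of $F$ at degree $\eta N$ causes an error at most $C^le^{N(2\tau^2-\eta\tau)}B$ on $[-1,1]$. Take $\tau=\eta/4$. Since $K$ reproduces the value at $1$ of the truncated series, (c) follows.
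\end{proof}

\subsection{Proof of Proposition \ref{second}}
Let $B_1,B_2$ be the values of $B$ for the two factors in \eqref{CS}. The product of $e^NB_1B_2$ with the density of $R$ is at most $N^C$. For given families $v,v'$, call a point \emph{harmless} if $|\langle v\otimes v'\rangle_R|\le C^le^{-cN}B_1B_2$ near it.

Suppose that an open set contains all points of $\{\|R\|_\op\le1\}$ which are not harmless. Then w.h.p.\ its complement contributes at most $C^le^{-cN}$ to $\E_O[f_vf_{v'}]$ in Lemma \ref{dual}. This follows from compactness, the first bound in Lemma \ref{small}(a), Lemma \ref{corner}(i),(iii) and Markov's inequality. It holds for all minors simultaneously, because apart from the factor $C^l$ our majorants do not depend on them.

By Lemma \ref{small}(a), a point with $\|R\|_\op\le1$ which is not harmless has $R_{aa}=m_a\Id$ and $m_1^2=m_2^2=1-\frac12\|R_{12}\|^2$. We make two observations about such points.
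\begin{itemize}
\item If $m_1=m_2$, then $\|R\|_\op=|m_1|+\|R_{12}\|_\op$. This forces $R\in\cC_2\cup\{\pm\Id\}$.
\item If $m_1=-m_2\ne0$ and $R_{12}\ne0$, then $|\psi(R)|<1$. Such a point is harmless when $v,v'$ are linear combinations of $v_\mu$ and $\cT_\bullet v_\mu$. Indeed, only $n$ near the pole and $Y$ near $0$ matter, and there each regular row contributes nearly $\psi(R)$.
\end{itemize}

\emph{The remainder.} Take $v=v'=(1-\cT_0-\cT_+-\cT_-)v_\mu$. At all remaining points, $(R_{11},A_1)$ is $(0,\Id)$ or $(\pm\Id,0)$. There $v$ is small by Lemma \ref{small}(b),(c). Hence
\begin{equation}\label{rem}
\E_O(p_\mu-f_\mu-f^+_\mu-f^-_\mu)^2\le C^le^{-cN}.
\end{equation}

\emph{The terms $f^\pm_\mu$.} By the symmetry $W\to-W$ it is enough to treat $f_\mu^+$. Let $\Omega_{\alpha\beta}$ be the generator of rotations in the coordinate plane $(\alpha,\beta)$. Let $P_j$ be the spectral projection of $-\sum_{\alpha<\beta}\Omega_{\alpha\beta}^2$ on $[j(j+N),\infty)$. It acts on polynomials in $Z$ and on functions of $W$, and commutes with $v\mapsto f_v$. It is a contraction for each seminorm. It kills the product of an invariant function and a polynomial of degree $j'<j$, since the eigenvalues on tensors of order $j'$ are at most $j'(j'+N-2)$.

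Take $v=v'=P_j\cT_+v_\mu$. By Lemma \ref{small}(b), a point which is not harmless has $m_1,m_2>0$, so it is $R=\Id$. Near it we may replace $\cT_+v_\mu$ by $v_\mu$. With $m=\frac12\Tr M$, consider
\[
\tilde v_\rho(Z)=e^{(1-\rho^2)\|Z\|^2/(2m)}\,\tilde v_\mu(\rho Z),\qquad\rho\in\mathbb C.
\]
It equals $\tilde v_\mu$ at $\rho=1$, and $P_j$ kills its Taylor coefficients in $\rho$ of order less than $j$. Each regular row carries the factor $m+\frac12|Z_i|^2+O(|Z_i|^4)$. For any fixed $\rho_0\ge2$ and small enough $A$, Cauchy's estimate on $|\rho|=\rho_0$ therefore gives
\[
\|P_jv_\mu\|_{M,A}^2\le C^l\rho_0^{-2j}\big(m^2+\tfrac12\|A\|^2+C\|A\|^4\big)^N.
\]
Near $\Id$ we have $\prod_a(m_a^2+\frac12\|R_{12}\|^2)=\psi(R)^2+O(d^4)$. So \eqref{CS} and Lemma \ref{corner}(iv),(v) show that w.h.p., for all $\mu$ and $j$,
\[
\E_O(P_jf^+_\mu)^2\le C^l\big(\rho_0^{-2j}N^{-2/3+o(1)}+e^{-cN}\big).
\]
The group $SO(N)$ satisfies a logarithmic Sobolev inequality with constant $C/N$ \cite[Section 4.4]{AGZ}. By hypercontractivity, $\|F\|_{L^4}\le C_0^{j+1}\|F\|_{L^2}$ on the range of $P_j-P_{j+1}$ for $j<N$, with $C_0\ge1$ absolute. Choose $\rho_0=2C_0$, and then $j_0=\lfloor\e N\rfloor$ with $\e$ small. Summing over $j<j_0$ gives
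\[
\E_O\big((1-P_{j_0})f^+_\mu\big)^4\le C^lN^{-4/3+o(1)},\qquad\E_O(P_{j_0}f^+_\mu)^2\le C^le^{-cN}.
\]
Together with \eqref{rem}, this proves (i).

\emph{The conditional mean.} Take $v=\cT_0v_{\mu+ij}$ and $v'=\cT_0v_{\mu'+ij}$. Only a neighborhood of $\cC_2$ remains, and there $\cT_0$ may be removed. By Lemma \ref{corner}(iv) we may further restrict to $d\le d_*$. The integrand is then $e^N\psi(R)^N(\Pi(o)+O(C^ld_*))$. Here $o\in O(2)$ is the polar part of $R_{12}$, and $\Pi(o)$ is the product over the nonregular rows, evaluated at $R_{12}=o$, $R_{11}=R_{22}=0$. By invariance, $o$ is uniform under the weight $\psi^N\one_{d\le d_*}$.

Except for a fraction $O(l/N)$ of the pairs $(i,j)$, these two rows are distinct and regular for $\mu$ and $\mu'$. They then contribute $|\langle\xi^1\xi^2\rangle|^2$, which is $1$ if $o$ is a reflection and $0$ otherwise. When $o$ is a reflection, two different factors among $1,\xi,\bar\xi,|\xi|^2$ pair to zero, and the phases from equal factors cancel. Thus $\Pi(o)=\one_{\mu=\mu'}\one_{\det o=-1}$. Since $d_*h=N^{o(1)}$, (ii) follows. \qed

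\section{Fourth Moments}\label{sec:four}

\begin{proposition}\label{fourth}
There are $t,\sigma,\eta>0$ such that, for all $l\ge1$ and $|\mu|,|\mu'|\le l$,
\[
\E[\Phi f_\mu^4]\le C^lN^{o(1)},\qquad\E[\Phi\,\tilde T_\mu^4]+\E\big[\Phi\Var_O\tilde U(\mu,\mu')\big]\le C^lN^{-1/3+o(1)}.
\]
\end{proposition}

In this section $k=4$, and $Q=(Q_{n^1},\dots,Q_{n^4})$ with $n=(n^a)\in(S^2)^4$. We write $R=H+x$, where $x$ is block diagonal and $H$ has zero diagonal blocks.

\subsection{Two inequalities}

\begin{lemma}\label{ineq}
We have $|\psi_Q(H)|\le\frac18\sum_a\|(H^2)_{aa}\|^2$. If $H^2=\Id$ and $|\psi(H)|=1$, then $H\in\cC_4$.
\end{lemma}

\begin{proof}
Put $X^a_{bc}=H_{ba}Q_aH_{ac}$ and $r_{ab}=\frac12\Tr Q_bX^a_{bb}$. By \eqref{psi}, $\psi_Q(H)$ is the sum of three products $r_{ab}r_{cd}$ and three traces $\Tr Q_bX^a_{bc}Q_cX^d_{cb}$, one for each unoriented $4$-cycle.

We have $|r_{ab}r_{cd}|\le\frac12(|r_{ab}|^2+|r_{cd}|^2)$ and $|r_{ab}|^2\le\frac12\|X^a_{bb}\|^2$. Apply the Cauchy--Schwarz inequality along both diagonals of a $4$-cycle. Its trace is then at most one quarter of the sum of $\|X^a_{bc}\|^2$ over its four corners. Consequently
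\[
|\psi_Q(H)|\le\frac18\sum_{a,b,c}\|X^a_{bc}\|^2=\frac18\sum_a\Tr Q_a(H^2)_{aa}Q_a^*(H^2)_{aa}\le\frac18\sum_a\|(H^2)_{aa}\|^2.
\]

Now let $H^2=\Id$ and $Q_a=\Id$. The numbers $r_{ab}=\frac12\|H_{ab}\|^2$ have row sums one. So opposite edges have equal weights, and the three products add up to $r_{12}^2+r_{13}^2+r_{14}^2>0$. The three traces are nonpositive, since $X^a_{bc}=-X^d_{bc}$. We have just shown that the absolute values of the six terms add up to at most one. Hence $|\psi|=1$ forces $r_{12}^2+r_{13}^2+r_{14}^2=1$, and so $H\in\cC_4$.
\end{proof}

The bound in Lemma \ref{ineq} is useful when $(H^2)_{aa}$ is close to $\Id$. We arrange this by a penalized form of the norm minimization of Kempf and Ness \cite{KN}. Let $g=g(H)$ minimize
\[
\tfrac14\|gHg^T\|^2-\log|\det g|+\big\|\log(g^Tg)^{1/2}\big\|^2
\]
over real invertible block diagonal matrices. We may take $g$ positive definite, and $\|\log g\|$ is bounded when $H$ is. Put $H'=gHg$. Comparison with $g=\Id$, and the variation $g\to(1+\e X)g$, give
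\begin{equation}\label{KN}
\tfrac14\|H'\|^2-\log\det g+\|\log g\|^2\le\tfrac14\|H\|^2,\qquad(H'^2)_{aa}=\Id-2\log g_{aa}.
\end{equation}
Write $\cL(y)=\log\max(|y|,e^{-3})$, and define
\begin{gather*}
\Theta=\tfrac12\|\log g\|^2+\tfrac14\|H'\|^2-2-\cL(\psi_Q(H')),\qquad u^2=\|\log g\|^2+\sum_a(1-n_0^a),\\
\delta=\min\Big(1,\ \min_x\big(\|H+x\|_\op-1\big)_+\Big).
\end{gather*}
By \eqref{KN}, $\Theta=\frac18\sum_a\|(H'^2)_{aa}\|^2-1-\cL(\psi_Q(H'))$. So $\Theta\ge0$ by Lemma \ref{ineq}.

\begin{lemma}\label{exponent}
Fix $C_1,c_1>0$. Let $t$ be small enough, and $\sigma=t^{3/2}$. Let $\|H\|\le C_1$, and let $b,D$ be real symmetric block diagonal matrices with $\|b\|\le1$ and $\|D\|\le6t$. Put
\[
\Lambda=\cL\big(\psi_Q(g(H+b+\ii D)g)\big)-\cL\big(\psi_Q(H')\big)-\frac{c_1}2u^2-\frac{\|b\|^2}{4\sigma}-\frac{\|D\|^2}{4(1-\sigma)}.
\]
Then $\Lambda-\big(\Theta+\frac{c_1}2u^2+c_1t\delta^3\big)\le-ct\dist(H,\cC_4)^3$.
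\end{lemma}

\begin{proof}
Constants in this proof do not depend on $t$. Put $d=\dist(H,\cC_4)$.

At $Q_a=\Id$, the term of first order in $D$ changes only the phase of $\psi$. So the difference of the two logarithms is at most $C(\|b\|+ut+t^2)$, and
\begin{equation}\label{crude}
\Lambda\le C(\sigma+t^2)-\|b\|^2/(8\sigma).
\end{equation}
Next, suppose $\delta<1$, and choose $R=H+x$ with $\|R\|_\op\le1+\delta$. Since $\Tr R^2=\|H\|^2+\|x\|^2$ and $\|H\|^2\ge8-Cu$ by \eqref{KN},
\begin{equation}\label{orth}
\|x\|^2+\|R^2-\Id\|\le C(\delta+u).
\end{equation}
If $\Theta,u,\delta\to0$ along a sequence, every limit point of $H$ therefore satisfies $H^2=\Id$ and $|\psi(H)|=1$, so it lies in $\cC_4$. Hence, for any fixed $\e_0>0$, the bracket in the statement is at least $c(\e_0)t$ when $d\ge\e_0$ or $u\ge\e_0$. By \eqref{crude}, it remains to treat $d,u,\|b\|\le\e_0$, with $\e_0$ a small constant. We use the coordinates $H=R_0+E$ of Lemma \ref{local}.

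\emph{A lower bound for the bracket.} The smooth function $\log|\psi_Q(H)|-\frac14\|H\|^2+2$ of $(H,n)$ has a critical point at $R_0$ and the poles. Since $H'=H+O(u)$, Lemma \ref{local} gives
\[
c\|E^\perp\|^2\le\Theta+C(u^2+ud+d^3).
\]
Suppose $\delta+u\le d$, so that $\|x\|\le C\sqrt d$ in \eqref{orth}. Up to $O(\|x\|^2+d\|x\|+d^2)$, the blocks $11,33,13,14$ of $R^2-\Id$ are $2E_{12}$, $2E_{34}$, $E_{23}+E_{14}$ and $E_{13}+E_{24}$. Thus $\|E^\parallel\|\le C(\delta+u+d^{3/2})$. In all cases we obtain $d\le C(\delta+u+\sqrt\Theta)$. So the bracket is at least $ctd^3$.

\emph{An upper bound for $\Lambda$.} Put $m_a=\frac12\Tr Q_a\big(g(b+\ii D)g\big)_{aa}$. Let $r_{ab}$ be as in Lemma \ref{ineq}, for $H'$. Every triangle contains two blocks of size $O(d)$. So \eqref{psi} gives
\[
\frac{\psi_Q(g(H+b+\ii D)g)}{\psi_Q(H')}=\Big(1+\frac{m_1m_2}{r_{12}}\Big)\Big(1+\frac{m_3m_4}{r_{34}}\Big)\Big(1+\sum_am_a\tau_a+O(d^2|m|^2)\Big),
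\]
with $\tau_a=O(d^2)$ and $\im\tau_a=O(ud^2)$. By \eqref{KN}, $r_{12},r_{34}=1+O(u+d^2)$. Moreover,
\[
\re m_a=O(\|b\|+u\|D\|),\qquad\sum_a|m_a|^2\le\tfrac12(1+Cu)(\|b\|^2+\|D\|^2).
\]
It follows that
\[
\Lambda\le C(u+d^2)\|D\|^2+C\|b\|^2+Cd^2(\|b\|+u\|D\|)-\frac{c_1}2u^2-\frac{\|b\|^2}{4\sigma}-\frac\sigma4\|D\|^2.
\]
Optimizing over $u$ and $\|b\|$, and using $t^2\ll\sigma$, we get $\Lambda\le C\sigma d^4+(Cd^2-\sigma/8)\|D\|^2$. The last term is positive only if $d\ge c\sqrt\sigma$. Hence $\Lambda\le C(\sigma+t^2/\sqrt\sigma)d^3\le Ct^{5/4}d^3$, which is smaller than half the bracket.
\end{proof}

\subsection{Localization}
Let $|\mu_a|\le l$ for $a=1,\dots,4$. Let $\mathcal D$ be either the identity, or the product of $\Omega_{\alpha\beta}$ acting on replicas $1,2$ and $\Omega_{\alpha\beta}$ acting on replicas $3,4$. Put
\[
V=\mathcal D(\cT_0v_{\mu_1}\otimes\dots\otimes\cT_0v_{\mu_4}),\qquad V^0=\mathcal D(v_{\mu_1}\otimes\dots\otimes v_{\mu_4}).
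\]

\begin{lemma}\label{loc}
For suitable $t,\sigma,\eta$, and with $d=\dist(R,\cC_4)$,
\[
e^{2N}\E\big[\Phi\langle V\rangle_R\big]=e^{2N}\E\big[\Phi\langle V^0\rangle_R\one_{d\le d_*}\big]+O(C^lN^{-10}).
\]
\end{lemma}

\begin{proof}
The constants are chosen in the order $t$, $\sigma=t^{3/2}$, $d_1$, $d_2$, $\eta$. Since the rows are independent, $\langle V\rangle_R$ is the integral of $P(n,R+\ii Y)$ against four copies of the kernel in \eqref{T}. Here $Y$ is block diagonal, and
\[
P(n,M)=\psi_Q(M)^{N-l'}\,\Pi(n,M),\qquad l'\le8l+2,
\]
where $\Pi$ is a polynomial with $|\Pi|\le(C(1+\|M\|)^4)^{l'}$ for bounded complex $n$. For bounded $M$ we thus have $|P|\le C^le^{N\cL(\psi_Q(M))}$. We split the integral over $R=H+x$ according to $H$.

\emph{Step 1: $\dist(H,\cC_4)\le d_2$.} For $H\in\cC_4$, \eqref{CS} and \eqref{row} give
\begin{equation}\label{vertex}
|\psi_Q(H+x+\ii Y)|\le\prod_a\big(1+\tfrac12\|x_{aa}\|^2+\tfrac12\|Y_{aa}\|^2\big)^{1/2}.
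\end{equation}
For $R\in\cC_4$, the function
\[
(n,Y)\mapsto\cL\big(\psi_Q(R+\ii Y)\big)-\frac{\|Y\|^2}{4(1-\sigma)}+\frac15\sum_a\log\frac{1+n^a_0}2
\]
therefore has a unique maximum, which is nondegenerate, at the poles and $Y=0$. This point remains critical for nearby real $R$, because the first derivatives of $\psi_Q(R+\ii Y)$ there are purely imaginary. So it remains the global maximum. By \eqref{K},
\[
|\langle V\rangle_R|\le C^lN^C\psi(R)^N\qquad\text{for }d\le d_1,
\]
with $d_1$ independent of $\eta$. After decreasing $d_1$, Lemma \ref{corner}(iv) removes the region $d_*\le d\le d_1$. If $d>d_1$ and $d_2$ is small, then $\|x\|\ge d_1/2$. By \eqref{vertex} and continuity, the Gaussian density of $x$ makes this region exponentially small.

It remains to replace $V$ by $V^0$ when $d\le d_*$. For polynomials $v_a$ of degree at most $2N$,
\begin{equation}\label{mult}
|\langle v_1\otimes\dots\otimes v_4\rangle_R|\le e^{CNd}\prod_a\|v_a\|_{0,\Id}.
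\end{equation}
On $\cC_4$ this is \eqref{CS}. Changing the covariance by $E$ amounts to applying $\exp(\frac12\sum_i\partial_{Z_i}E\partial_{Z_i}^T)$. In the Fock norm, $\sum_i\|\partial_{Z_i}v\|^2\le2N\|v\|^2$, and the contractions within one replica have norm at most $CN$. So the exponent has norm at most $CN\|E\|$ on the projective tensor product, which proves \eqref{mult}. Since $\Omega_{\alpha\beta}$ has norm at most $CN$, Lemma \ref{small}(c) gives $\langle V-V^0\rangle_R=O(C^le^{-cN})$ for $d\le d_*$. This error is negligible.

\emph{Step 2: $\dist(H,\cC_4)>d_2$.} We show that this part is $O(C^le^{-cN})$. Complete the square in \eqref{T}. The integrals over $c$ and $Y$ become a superposition, of total mass at most $N^C$, of operators $F(x)\mapsto\E F(x+c'+\ii Y)$. Here $c'$ is real with $\|c'\|\le2\eta$, and $Y$ is Gaussian with variance $2(1-\sigma)/N$ in each of its twelve coordinates.

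For a polynomial $F$ we have $\E F(x+\ii Y)=\E F(x+b+\ii Y')$, where $b$ and $Y'$ are independent Gaussian with variances $2\sigma/N$ and $2/N$. The second is also the variance of $x$. If $\gamma$ is the density of $x$, a shift of contour gives
\[
\gamma(x)\,\E F(x+\ii Y)=\Big(\frac N{4\pi}\Big)^{12}\int\E F(b+\ii D)\,e^{-\frac N4\|D\|^2-\frac{\ii N}2\Tr Dx}\,\rd D.
\]
We integrate this against $\varphi(H+x)$. By Lemma \ref{corner}(ii) and the Paley--Wiener--Schwartz theorem, the integral $\int\varphi(H+x)e^{-\ii N\Tr Dx/2}\,\rd x$ vanishes for $\|D\|>6t$. By Lemma \ref{corner}(iii), its modulus is at most $e^{-ctN\delta^3+o(N)}$. Shift $b$ to $b-\ii\sigma D$ and rename $(1-\sigma)D$ as $D$. We are left with bounding the integral over $H$ and $b$ of
\begin{equation}\label{far}
\Big|\int\prod_aK(n_0^a)\,P(n,H+c'+b+\ii D)\,\rd n\Big|\,
\exp N\Big(2-\frac{\|H\|^2}4-\frac{\|b\|^2}{4\sigma}-\frac{\|D\|^2}{4(1-\sigma)}-ct\delta^3+o(1)\Big),
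\end{equation}
uniformly in $\|D\|\le6t$. For a large absolute constant $C_1$, the polynomial growth of $\psi_Q$ disposes of $\|H\|>C_1$ and of $\|b\|>1$.

For the remaining $H$, write $g_{aa}=(\det g_{aa})^{1/2}\hat g_a$, and let $e^{\pm\theta_a/2}$ be the eigenvalues of $\hat g_a$. The map $Q_n\mapsto\hat g_aQ_n\hat g_a$ acts on $n$ by an element of $SO(3,\mathbb C)$, so it preserves the integral of a polynomial over $S^2$. We make this substitution in \eqref{far}. It replaces $\psi_Q(M)$ by $\psi_Q(gMg)/\det g$. It replaces $n^a_0$ by $n^a_0\cosh\theta_a+\ii n'\sinh\theta_a$, where $n'$ is real and $n'^2\le1-(n_0^a)^2$. Now
\[
\Big|\frac{1+n_0^a\cosh\theta_a+\ii n'\sinh\theta_a}2\Big|\le\frac{\cosh\theta_a+n^a_0}2\le e^{\theta_a^2/4-c(1-n_0^a)}.
\]
Since $\sum_a\theta_a^2\le2\|\log g\|^2$ and $\kappa\le N/2$, the four kernels are bounded in total by
\[
\exp N\Big(\tfrac14\|\log g\|^2-c\sum_a(1-n_0^a)+4\e(\eta)\Big).
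\]
By \eqref{KN} and the definition of $\Theta$,
\[
2-\tfrac14\|H\|^2-\log\det g\le-\tfrac12\|\log g\|^2-\Theta-\cL(\psi_Q(H')).
\]
Removing $c'$ costs $O(\eta)$ in the exponent. So Lemma \ref{exponent} applies, with $c_1$ independent of $t$; this is where $t$ is chosen. It bounds \eqref{far} by $C^l\exp N(-ctd_2^3+4\e(\eta)+C\eta+o(1))$. We finally choose $\eta$ small.
\end{proof}

\subsection{Proof of Proposition \ref{fourth}}
By Lemmas \ref{dual}, \ref{loc} and \ref{corner}(v), it is enough to bound the ratio $\langle V^0\rangle_R/\psi(R)^N$ for $d\le d_*$. This ratio is always $O(C^l)$, which gives the first claim. Each row whose contribution vanishes at the nearest point of $\cC_4$ gains a factor $Cd_*$.

In $\tilde T_\mu^4$ we have $\mu_a=\mu+i_ai_a$. If row $i_a$ is regular for the other three replicas, its contribution vanishes on $\cC_4$, because the partner of replica $a$ can only be contracted with itself. After averaging over the indices, the ratio is at most $C^l(d_*+l/N)^4$.

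For the variance we use the Poincar\'e inequality on $SO(N)$,
\[
\Var_O\tilde U(\mu,\mu')\le\frac CN\sum_{\alpha<\beta}\E_O\big(\Omega_{\alpha\beta}\tilde U(\mu,\mu')\big)^2.
\]
Each summand is an average over $i,j,i',j'$ of terms from Lemma \ref{loc}, with
\[
\mu_1=\mu+ij,\qquad\mu_2=\mu'+ij,\qquad\mu_3=\mu+i'j',\qquad\mu_4=\mu'+i'j'.
\]
We show that the sum over $\alpha<\beta$ of the averaged ratios is at most $C^lN^{2/3+o(1)}$.

Near the pairings $(13)(24)$ and $(14)(23)$, each of the rows $i,j,i',j'$ has odd degree within a pair of replicas. It gains $Cd_*$ unless it coincides with $\alpha$, $\beta$ or another nonregular row. The sum is thus at most $C^lN^2(d_*+l/N)^4$.

Near $(12)(34)$, every Wick contraction between replicas $1,2$ and replicas $3,4$ costs $Cd_*$. If exactly one of $\alpha,\beta$ is regular for all four replicas, then $\Omega_{\alpha\beta}$ makes the degree of that row in replicas $1,2$ odd, and we gain $Cd_*$. Suppose that both are regular. Perform first the contractions within replicas $1,2$, an operation which commutes with $\Omega_{\alpha\beta}$. The two rows then carry $\Omega_{\alpha\beta}\big(F(Z_\alpha)F(Z_\beta)\big)$, where $F=F_0+F_2+F_4$ is an even polynomial, split by degree. The terms of degree less than four are
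\[
F_0^2+F_0\big(F_2(Z_\alpha)+F_2(Z_\beta)\big),
\]
and they are rotation invariant. So at least four contractions with replicas $3,4$ are needed, and we gain $Cd_*^4$. The sum is at most $C^l(N^2d_*^4+Nd_*+1)$, as required. \qed

\section{Conclusion of the Proof}\label{sec:conc}

\subsection{Proof of Proposition \ref{gauss}}
Choose $\e$ so small that $\sum_{l\le\e N+1}\binom Nl^2C^l\le e^{cN/2}$, with the constants of Proposition \ref{second}. By a union bound, w.h.p.\ $|p''_\mu|\le1/N$ for all $|\mu|\le\e N+1$. Let $\cG$ be the intersection of this event with the spectral event on which Proposition \ref{second} and Lemma \ref{corner}(i) hold and $h=N^{1/3+o(1)}$.

For $l>\e N$, the claims follow from the standard bound $|\per A|\le\|A\|_\op^n$ for $n\times n$ matrices, after increasing $C$. For $l\le\e N$, Propositions \ref{second} and \ref{fourth} give, up to factors $C^lN^{o(1)}$,
\begin{gather*}
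\|\one_\cG f_\mu\|_{L^4}\le N^{1/6},\qquad\|\one_\cG(p_\mu-f_\mu)\|_{L^4}\le N^{-1/3},\\
\E[\one_\cG\tilde T_\mu^4]+\E\Big[\one_\cG\big(\tilde U(\mu,\mu')-\tfrac h2\one_{\mu=\mu'}\big)^2\Big]\le N^{1/3}.
\end{gather*}
The inequalities of Minkowski and H\"older finish the proof. \qed

\subsection{A comparison theorem}\label{sec:comp}
We return to general Wigner matrices. Let $D_{ij}$ be the derivative in the entry $(i,j)$, taken before symmetry is imposed, so that $D_{ij}p_\mu=p_{\mu+ij}$.

A \emph{letter} $e$ is either a pair $\{i,j\}$, with operators $\mathcal O_e=\{1,D_{ij},D_{ji},D_{ij}D_{ji}\}$, or a singleton $\{i\}$, with $\mathcal O_e=\{1,D_{ii}\}$. We write $\E_e$ for the average over a letter which is a uniform pair or a uniform singleton, each with probability $\frac12$.

Let $S$ be the vector $(p_{ij}/N)_{i,j}\in\R^{N^2}$, or one of the scalars $p_\emptyset$ and $T_\emptyset$. For a word $w=(e_1,\dots,e_l)$, let $B_w$ be the matrix with columns $D_1\cdots D_lS$, where $D_j\in\mathcal O_{e_j}$. Let $\Gamma_w=B_w^TB_w$. Fix $\lambda\in(0,\frac1{32})$, and for a family $X=(X_w)$ of matrices set
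\[
\tn{X}^2=\sum_{l\ge0}\lambda^l\,\E_{e_1}\cdots\E_{e_l}\|X_{(e_1,\dots,e_l)}\|^2.
\]
Define
\[
\cN=\tn{\Gamma}^2,\qquad G_w=\Gamma_w-\Gamma_\emptyset\Id,\qquad\mathcal V=\tn{G}^2/\cN.
\]
The empty minor is a nonzero constant, so $\cN>0$. Since $\Gamma_\emptyset\le\tn{\Gamma}$, we have $\mathcal V\le C$.

\begin{lemma}\label{comparison}
Let $W$ be a Wigner matrix and $W'$ a GOE matrix. For smooth bounded $F$,
\[
\big|\E F(\log\cN(W))-\E F(\log\cN(W'))\big|\le C\max_{1\le j\le4}\|F^{(j)}\|_\infty,\qquad
\E\,\mathcal V(W)\le C\big(\E\,\mathcal V(W')+N^{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $\Gamma^e=(\Gamma_{we})_w$ and $G^e=(G_{we})_w$. Put $a_e^4=\tn{\Gamma^e}^2/\cN\ge1$ and $\mathcal V_e=\tn{G^e}^2/\cN$. By construction, for every matrix $W$,
\begin{equation}\label{sob}
\E_ea_e^4\le1/\lambda,\qquad\E_e\mathcal V_e\le\mathcal V/\lambda,\qquad a_e^4\le C+2\mathcal V_e.
\end{equation}

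\emph{Derivatives.} Let $\partial$ be the derivative in the symmetric entry $W_e$. Increasing $W_e$ by $\tau$ applies $(1+\tau D_{ij})(1+\tau D_{ji})$ to $B_w$, or $1+\tau D_{ii}$ for a singleton. So $\partial^j\Gamma_w$ is a linear combination of blocks of $\Gamma_{we}$, with coefficients independent of $w$. The multiples of the identity cancel in $\partial^jG_w$, and hence $\tn{\partial^jG}\le C\tn{G^e}$.

We also have $\tn{\partial^j\Gamma}+\tn{\partial^jG}\le Ca_e^j\sqrt\cN$. This is clear for $j\ne1$. For $j=1$ it follows from $\|X^TB\|^2\le\|X^TX\|\,\|B^TB\|$. For $1\le j\le4$ we deduce
\begin{equation}\label{der}
|\partial^j\log\cN|\le Ca_e^j,\qquad|\partial^j\mathcal V|\le Ca_e^4\min(1,\mathcal V_e)\le C\mathcal V_e,
\end{equation}
where the last step uses \eqref{sob}.

\emph{Stability.} By \eqref{sob}, $a_e\le C\sqrt N$. Let $\tau=x/\sqrt N$. The triangle inequality for the Schatten $4$-norm of the family $B$ shows that $\cN$ changes by a factor at most $C(1+|x|)^8$, in either direction. The matrix $B_{we}$ is multiplied on the right by $\Id+O(|\tau|+\tau^2)$, with the error in operator norm. Therefore
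\begin{equation}\label{stab}
a_e(W_e+\tau)\le C(1+|x|)^Ca_e(W_e),\qquad\mathcal V_e(W_e+\tau)\le C(1+|x|)^C\big(\mathcal V_e(W_e)+N^{-1}\big).
\end{equation}

\emph{Interpolation.} As in \cite{KY}, let $W^s$ have independent entries, each taken from $W$ with probability $s$ and from $W'$ otherwise. For an observable $\Psi$, the derivative $\frac{\rd}{\rd s}\E\Psi(W^s)$ is the sum over $e$ of the change in $\E\Psi$ when the law of the entry $W_e$ is switched from one ensemble to the other.

Expand $\Psi$ around $W_e=0$. For a pair, three moments agree, and the remainder involves $N^{-2}\partial^4\Psi$. For a singleton, one moment agrees, and the remainder involves $N^{-1}\partial^2\Psi$. We bound these by \eqref{der}. By \eqref{stab}, the value of $W_e$ in these bounds may be replaced by its value in $W^s$. Summing over $e$ and using \eqref{sob}, we get
\[
\Big|\frac{\rd}{\rd s}\E F(\log\cN)\Big|\le C\max_{1\le j\le4}\|F^{(j)}\|_\infty,\qquad
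\Big|\frac{\rd}{\rd s}\E\,\mathcal V\Big|\le C\big(\E\,\mathcal V+N^{-1}\big).
\]
Integration and Gr\"onwall's lemma conclude the proof.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{edge}}
Choose $\lambda$ small compared with the constant in Proposition \ref{gauss}. First take $S=(p_{ij}/N)$, so that $\Gamma_\emptyset=U$. The entries of $\Gamma_w$ are zero or of the form $U(\mu,\mu')$. If the letters of $w$ are disjoint, its columns correspond to distinct $\mu$. A word of length $l$ fails to be disjoint with probability $O(l^2/N)$. So for the GOE, Proposition \ref{gauss} gives
\[
\E\big[\one_\cG\tn{\Gamma-\tfrac h2\Id}^2\big]\le CN^{1/2}.
\]
As $h=N^{1/3+o(1)}$, we get $\mathcal V\to0$ and $U/h\to\frac12$ in probability.

By Lemma \ref{comparison}, $\mathcal V\to0$ for every Wigner matrix. This implies $\log U=\frac12\log\cN+O_\P(1)$. Apply the first part of the lemma to test functions varying on the scale $\sqrt{\log N}$. With \eqref{bmp} and \eqref{h}, we obtain for every Wigner matrix
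\begin{equation}\label{U}
\frac{\log U-\frac13\log N}{\sqrt{\frac43\log N}}\to\mathrm N(0,1).
\end{equation}
The same comparison for $S=p_\emptyset$ and $S=T_\emptyset$ shows that w.h.p.
\begin{equation}\label{infl}
p_\emptyset^4+\frac1N\sum_ip_{ii}^4+\frac1{N^2}\sum_{i,j}p_{ij}^4\le N^{0.7},\qquad T_\emptyset^4\le N^{0.6}.
\end{equation}

Border $W$ with a new row and column $(y_i/\sqrt N)$ and a diagonal entry $y_0/\sqrt N$, with the laws of Definition \ref{def}. The resulting matrix $\hat W$ is $\sqrt{1+1/N}$ times a Wigner matrix of size $N+1$. This scaling changes the permanent by a bounded factor. We have
\[
e^{N/2}\per\hat W=\frac2N\sum_{i<j}y_iy_jp_{ij}+T_\emptyset+\frac1N\sum_i(y_i^2-1)p_{ii}+\frac{y_0p_\emptyset}{\sqrt N}.
\]
By \eqref{U} and \eqref{infl}, the last three terms are $o_\P(\sqrt U)$. Given $W$, the first is a multilinear form of variance $(2+o(1))U$. The influence of the variable $y_i$ is
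\[
\frac4{N^2}\sum_{j\ne i}p_{ij}^2\le\frac4{\sqrt N}\Big(\frac1{N^2}\sum_{i',j}p_{i'j}^4\Big)^{1/2}=o(U).
\]
For a multilinear form of bounded degree whose influences are negligible relative to its variance, the distribution function is uniformly close to that obtained with Gaussian variables \cite{MOO}. A quadratic polynomial in Gaussian variables with unit $L^2$ norm lies in $[-\e,\e]$ with probability $O(\sqrt\e)$ \cite{CW}. With Chebyshev's inequality for the upper bound, we conclude that
\[
\log|\per\hat W|=-\tfrac N2+\tfrac12\log U+O_\P(1).
\]
Theorem \ref{main} now follows from \eqref{U}.

For the GOE, the right side equals $-\frac12\log|\det(4-W^2)|+O_\P((\log N)^{1/5})$, by \eqref{h} and $\ell(2)=\frac12$. It remains to pass from size $N$ to size $N+1$ in this determinant. By \eqref{move}, for both sizes we may replace $\pm2$ with $\zeta=\pm2+\ii N^{-2/3}$, at a cost $O_\P(1)$. By Lemma \ref{law}, the rescaling costs $O_\P(1)$, and the Schur complement $\zeta-y_0/\sqrt N-y^T(\zeta-W)^{-1}y/N$ tends to $\pm1$ in probability. This proves Theorem \ref{edge}. \qed

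\appendix
\section{Corners of GOE Matrices}\label{app}

We prove Lemma \ref{corner}. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $W$. Put
\[
u=z-2,\qquad w=e^{L(z)+L(-z)},\qquad\Xi=N^{2/3}\max(z-\lambda_{21},\,z+\lambda_{N-20}).
\]
We use two standard facts. First, the variables $N^{2/3}(\lambda_j-2)$ converge to the $\mathrm{Airy}_1$ point process \cite{AGZ,RRV}, which almost surely has no point at $0$. Second, every fixed moment of $\Xi$ is at most $N^{o(1)}$, by rigidity \cite{EYY}.

\subsection{The Stieltjes transform}
Let $s(\zeta)=\frac1N\Tr(\zeta-W)^{-1}$ and $m(\zeta)=\frac12(\zeta-\sqrt{\zeta^2-4})$, so that $m(2+x)=1-\sqrt x+O(x)$. The next lemma and its proof are the Gaussian case of the method of \cite{BMP}.

\begin{lemma}\label{law}
Fix $A>0$. For $\zeta=E+\ii y$ with $y>0$ and $|E|\le2+Ay$, and all $p\ge1$, we have $\|s(\zeta)-m(\zeta)\|_{L^p}\le C\sqrt p/(Ny)$.
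\end{lemma}

\begin{proof}
Put $P=s^2-\zeta s+1=(s-m)(s-1/m)$, $\Delta=|s-m|$ and $\Delta'=\Delta+|\zeta^2-4|^{1/2}$. In this region $\im(1/m)\ge c|\zeta^2-4|^{1/2}$, while $\im s<0$. Hence $|P|\ge c\Delta\Delta'$. Also $|\im s|+|2s-\zeta|\le C\Delta'$. Integration by parts in the eigenvalue density gives
\[
\E[FP]=-\frac1{N^2}\E\sum_i\Big(\frac F{(\zeta-\lambda_i)^2}+\frac{2\,\partial_{\lambda_i}F}{\zeta-\lambda_i}\Big).
\]
Take $F=P^{p-1}\bar P^p$ with $p$ an integer, and use $\sum_i|\zeta-\lambda_i|^{-2}=N|\im s|/y$. Then
\[
\E|P|^{2p}\le C\,\E\Big[|P|^{2p-1}\frac{\Delta'}{Ny}\Big]+Cp\,\E\Big[|P|^{2p-2}\frac{\Delta'^2}{(Ny)^2}\Big].
\]
By H\"older's inequality, $\|P\|_{L^{2p}}\le C\sqrt p\,\|\Delta'\|_{L^{2p}}/(Ny)$. Since $\Delta'$ is an increasing function of $\Delta$, we have $\|\Delta\Delta'\|_{L^{2p}}\ge\|\Delta\|_{L^{2p}}\|\Delta'\|_{L^{2p}}$. The lemma follows.
\end{proof}

Thus the increment of $L$ along a segment in this region is subgaussian, with scale $C\int|\rd\zeta|/\im\zeta$. We record three consequences.

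First, let $E\in[2,2+y]$ with $y$ small, and suppose that no eigenvalue is within $\e y$ of $E$. Then $|L(E+\ii y)-L(E)|\le C_\e Ny|\im s(E+\ii y)|+CNy^{3/2}$. We use this for $(E,y)=(2,N^{-2/3})$ and $(z,u)$, and join the two complex points by a segment. This gives
\begin{equation}\label{move}
L(\pm2+\ii N^{-2/3})=L(\pm2)+O_\P(1),\qquad L(\pm z)=L(\pm2)+O_\P(\omega^{3/2}).
\end{equation}

Second, w.h.p.\ $u/2\le z-\lambda_1\le z-\lambda_2\le2u$. Comparing term by term with $s(z+\ii u/10)$, we find that w.h.p.
\begin{equation}\label{sz}
\tfrac12\sqrt u\le1-s(z)\le2\sqrt u,\qquad\sum_i(z-\lambda_i)^{-2}\le CN^{4/3}.
\end{equation}
The same holds for $-W$.

Third, for each fixed $p\ge1$,
\begin{equation}\label{wmom}
\E[w^p\,|\,R]\le(1+\|R\|)^{C_p}e^{C_p(\log N)^2}.
\end{equation}
To see this, note that $L(z)\le L(z+\ii u)+C\omega^{3/2}$ always. Replace the corner $R$ by an independent copy $R'$, which produces a GOE matrix independent of $R$. This changes $|\det(z+\ii u-W)|$ by a factor at most $(1+\|R-R'\|/u)^8$. For the new matrix, $L(z+\ii u)-L(z+\ii N)$ is subgaussian with scale $C\log N$, and $L(z+\ii N)\le N^{-2}\sum_i(z-\lambda_i)^2$. H\"older's inequality gives \eqref{wmom}.

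\subsection{The cutoff}

\begin{lemma}\label{outlier}
For every $\e>0$ there are $\e',d_0>0$ such that, for $d_*\le d\le d_0$ and any corner $R$ of size at most $8$,
\[
\P\big(\|W\|_\op\le2+\e'd^2\,\big|\,R\big)\le\exp\Big(-\frac N6\sum_ib_i^3+\e Nd^3\Big),\qquad b_i=\min(x_i-1,d)_+.
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is diagonal. Let $W'$ be the complementary corner, and let $Y_i$ be the columns of the off-diagonal block. Put $y=\e'd^2$ and $E=2+y$. If $R_{ii}=x_i>1$, then on the event in question $W'<E$ almost surely, and the Schur complement gives
\[
Y_i^T(E-W')^{-1}Y_i\le E-x_i\le1-b_i+y.
\]
For $R_{ii}<-1$ the same holds with $-W'$. Given $W'$, these conditions are independent. By Chernoff's bound, each has probability at most
\[
e^{Nb_i^2(1-b_i+y)/2}\Big(\frac{\det(E-W')}{\det(E+b_i^2-W')}\Big)^{1/2}.
\]
The ratio of determinants only increases in modulus when $E$ is replaced by $E+\ii y$. By Lemma \ref{law} and interlacing, its logarithm is then
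\[
-N\big(b_i^2-\tfrac23b_i^3\big)+O\big(N(\sqrt{\e'}d^3+d^4)\big),
\]
except with probability $e^{-c(Nd^3)^2}$. The lemma follows.
\end{proof}

Let $n=\lfloor tN/30\rfloor$ and $a_j=e\,(n/j)^{4/5}$ for $j\le n$. Let $\varrho$ be the probability density proportional to $\prod_j(\sin(a_jx)/(a_jx))^2$. It has exponential type $2\sum_ja_j\le tN$, and its normalizing factor is at most $CN$. Counting the indices with $a_jx\ge e$, we see that its mass outside $[-x,x]$ is at most
\begin{equation}\label{tail}
CNe^{-nx^{5/4}}\quad(x\le1),\qquad CN(ex)^{-n}\quad(x\ge1).
\end{equation}
Define
\[
\chi=\varrho*\one_{[-z+N^{-2/3},\,z-N^{-2/3}]},\qquad\Phi=w^2\det\chi(W).
\]

\begin{proof}[Proof of Lemma \ref{corner}(i)--(iv)]
W.h.p.\ $\|W\|_\op\le z-2N^{-2/3}$, and then $\det\chi(W)\ge\frac12$. With \eqref{bmp} and \eqref{move}, this proves (i).

By the Phragm\'en--Lindel\"of principle, $|\chi(\zeta)|\le e^{tN|\im\zeta|}$. When the corner is complex, the Schur form shows that $\sum_i|\im\lambda_i|$ is at most the trace norm of $\im R$, hence at most $3\|\im R\|$. Since $w^2$ is a polynomial of degree at most $32$ in $R$, (ii) follows.

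For (iii) and (iv), split according to whether $\|W\|_\op\le2+\e'd^2$. On this event we use Lemma \ref{outlier}, \eqref{wmom} and H\"older's inequality. On its complement, $\det\chi(W)\le CNe^{-ctNd^{5/2}}$ by \eqref{tail}. The choice $\e=\frac1{12}$ and $d=d_0\min(1,\|R\|_\op-1)_+$ gives (iii) for bounded $R$; if $d<d_*$, \eqref{wmom} alone suffices. For large $R$ we use the second bound in \eqref{tail}.

For (iv), take $d=\dist(R,\cC)$. If $d_1$ is small in terms of $\e$ and $t$, we obtain
\[
\varphi(R)\le\exp\Big(-\frac N6\sum_i(x_i-1)_+^3+2\e Nd^3\Big).
\]
By Lemma \ref{local}, the integrand in (iv), including the density of $R$, is then at most
\[
N^C\exp N\Big(-c\|E^\perp\|^2-\frac16\sum_i(1-x_i)_+^3+2\e d^3+Cd^4\Big)\le N^Ce^{-cNd^3}
\]
for small $\e$. Since $Nd_*^3=(\log N)^6$, this proves (iv).
\end{proof}

\subsection{The critical window}
Fix a spectrum with $\|W\|_\op<z$. Let $\nu$ be the conditional law of $R$, multiplied by $\prod_ie^{N\ell(z)/2}(z-x_i)^{-N/2}$. Note that $-\frac12\log(2-x)=\frac14(x^2-1)+\frac16(x-1)^3+O((x-1)^4)$. So the first two claims of Lemma \ref{local} and the expansion of $\ell$ give
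\begin{equation}\label{nu}
\mathcal I(\cC)=\int_{d\le d_*}\exp\big(-(1+o(1))Nq(E^\perp)+O(\omega^{3/2})\big)\,\rd\nu.
\end{equation}

\begin{lemma}\label{balls}
Suppose that $R_1$ has $r_+\le4$ eigenvalues within $Cd_*$ of $1$, and that its other $r_-\le4$ eigenvalues are within $Cd_*$ of $-1$. Let $\mathcal B$ be the ball of radius $AN^{-1/2}$ around $R_1$, with $A$ fixed. Put $r_*=\frac12\sum_\pm r_\pm(r_\pm+1)$. Then
\[
\nu(\mathcal B)\le Ce^{-(r_+L(z)+r_-L(-z))/2}\big(N^{-1/6}\,\Xi\big)^{r_*}.
\]
If $A$ is large, then w.h.p.\ $\nu(\mathcal B)\ge e^{-C\omega^{3/2}}(Nw)^{-1}$ for all $R_1$ with $r_\pm=2$ and eigenvalues within $N^{-1/3}$ of $\pm1$.
\end{lemma}

\begin{proof}
By invariance, we may assume that $R_1$ is diagonal. Take independent uniform frames $\hat X_\pm$ with $r_\pm$ columns, and put $R_\pm=\hat X_\pm^TW\hat X_\pm$. Let $\hat X=(\hat X_+,\hat X_-)$ and $\Sigma=\hat X^T\hat X$. The frame $\hat X\Sigma^{-1/2}$ is uniform and independent of $\Sigma$, and we use it to define $R$.

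The event $\|\Sigma-\Id\|\le CN^{-1/2}$ has probability at least $\frac12$. On it, $R\in\mathcal B$ implies that $R_\pm$ are within $O(1/N)$ of the diagonal blocks of $R$. In that case $\prod_i(z-x_i)^{N/2}$ is within a constant factor of $\prod_\pm\det(z\mp R_\pm)^{N/2}$.

The weight
\[
\prod_\pm\det(z\mp W)^{r_\pm/2}\det(z\mp R_\pm)^{-N/2}
\]
is a probability density for the two frames. Indeed, integrating out the Gram matrices shows that it is the density of the polar parts of $X_\pm=(z\mp W)^{-1/2}G_\pm/\sqrt N$, with $G_\pm$ independent standard Gaussian matrices. It remains to estimate probabilities under this law. Let $g_i$ be the rows of $G_+$ in the eigenbasis of $W$. Then
\[
z-R_+=M^{-1/2}M_0M^{-1/2},\qquad M=\frac1N\sum_i\frac{g_i^Tg_i}{z-\lambda_i},\qquad M_0=\frac1N\sum_ig_i^Tg_i.
\]

\emph{Upper bound.} The spectrum of $R_+$ depends only on the column space of $G_+$, which is independent of $M_0$. By invariance under conjugation, $R_+$ is independent of the spectrum of $M_0$. We may therefore assume $M_0=\Id+O(N^{-1/2})$, and then $M$ must lie in a given ball of radius $CN^{-1/2}$.

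Put $\theta=1/(N(z-\lambda_{21}))$. The first $21$ terms of $M$ show that its characteristic function at $Y$ has modulus at most $(1+\theta^2\|Y\|^2)^{-21/4}$. This is integrable in dimension at most $10$. So $M$ has density at most $C\theta^{-r_+(r_++1)/2}$. The same applies to $R_-$, and the upper bound follows.

\emph{Lower bound.} Assume \eqref{sz} for $W$ and $-W$. Reveal all the Gaussian variables except $g_1,g_2$ and the two corresponding rows of $G_-$ at the lower edge. By Chebyshev's inequality, the following hold with probability at least $\frac12$.
\begin{itemize}
\item The revealed part of $M$ is $s(z)\Id+O(N^{-1/3})$, and that of $M_0$ is $\Id+O(N^{-1/2})$. The same holds at the lower edge.
\item The revealed parts of $X_+^TX_-$ and $X_+^TWX_-$ are $O(N^{-1/2})$. Here we use $\sum_i(z^2-\lambda_i^2)^{-1}=O(N)$.
\item The revealed rows of $G_\pm$ with indices $1,2,N-1,N$ are bounded.
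\end{itemize}
The target value of $M$ is $(z-R_1^+)^{-1}=\Id+O(N^{-1/3})$, where $R_1^+$ is the positive block of $R_1$. By \eqref{sz}, it exceeds the revealed part by a positive matrix whose eigenvalues are of order $\sqrt\omega N^{-1/3}$. The two hidden terms have weights of order $N^{-1/3}/\omega$. So they reach the target within $N^{-1/2}$, with $|g_1|^2+|g_2|^2\le C\omega^{3/2}$, with probability at least $e^{-C\omega^{3/2}}(N^{-1/6})^3$. The same holds independently at the lower edge. The hidden rows then contribute $o(N^{-1/2})$ to $M_0$ and to the cross terms. Hence $\Sigma=\Id+O(N^{-1/2})$ and $R\in\mathcal B$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{corner}(v)]
Cover the domain in \eqref{nu} by balls of radius $N^{-1/2}$. The sets $\cC_4,\cC_2,\cC_+$ have dimensions $2,1,0$. The coordinate $E^\parallel$ has dimensions $14,3,4$, and $r_*=20,6,10$. The Gaussian factor is summable in the remaining directions. So when $\|W\|_\op<z$, up to factors $e^{C\omega^{3/2}}$,
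\[
\mathcal I(\cC_4)\le w^{-2}\,\Xi^{20},\qquad\mathcal I(\cC_2)\le w^{-1}\,\Xi^6,\qquad\mathcal I(\cC_+)\le N^{-1}e^{-2L(z)}\,\Xi^{10}.
\]
With \eqref{bmp} and \eqref{move}, the third bound gives the claim on $\mathcal I(\cC_+)$.

The first bound gives $\E[\Phi\,\mathcal I(\cC_4)\one_{\|W\|_\op<z}]\le N^{o(1)}$. If $\|W\|_\op\ge z$, then $\Phi\le w^2e^{-cN^{1/6}}$ by \eqref{tail}. For $d\le d_*$, the product of $e^{2N}\psi^N$ with the density of $R$ is at most $e^{C(\log N)^6}$, by Lemma \ref{local}. So this event is negligible by \eqref{wmom}.

Finally, the points near $\cC_2$ with $E^\perp=0$ and $d\le N^{-1/3}$ contain the centers of $cN$ disjoint balls of radius $AN^{-1/2}$. The lower bound in Lemma \ref{balls} gives $h\ge e^{-C\omega^{3/2}}w^{-1}$ w.h.p. Since $\Xi=O(\omega)$ w.h.p., we get $\log h=-\log w+O_\P(\omega^{3/2})$. Now \eqref{h} follows from \eqref{move}.
\end{proof}

\end{document}
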